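\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\V}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{On the central limit theorem for the empirical Wasserstein distance under the null hypothesis}
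\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $1$-Wasserstein distance between an empirical measure and its population law is asymptotically normal in every dimension $d\ge5$, for densities bounded away from zero and infinity on a convex body or a torus. For the uniform law on the torus, the fluctuations have the exact order $n^{-1/2-1/d}$ and the rescaled variance converges. The proof treats the Kantorovich potential as a multivariate sample quantile and shows that it stabilizes. We apply the results to critical values of the Wasserstein test and to the limit law of the empirical potential.
\end{abstract}

\section{Introduction}
Let $X_1,X_2,\ldots$ be iid with law $P$, and let $P_n$ be the empirical measure of the first $n$ observations. The Wasserstein distance of order one is
\[
 W(P_n,P)=\sup\Big\{\int f\diff(P_n-P): f\text{ is $1$-Lipschitz}\Big\}.
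\]
On the real line this is the $L^1$-distance between the empirical and the true quantile function. If the distribution function $F$ of $P$ satisfies $\int\sqrt{F(1-F)}<\infty$, then del Barrio, Gin\'e and Matr\'an \cite{BGM} show that
\begin{equation}\label{E:Line}
 \sqrt n\,W(P_n,P)\Rightarrow\int_\R|\mathbb B(F(t))|\diff t,
\end{equation}
where $\mathbb B$ is a Brownian bridge.

In higher dimensions the mean is well understood. For the uniform law it has order $n^{-1/2}(\log n)^{1/2}$ if $d=2$, by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, and order $n^{-1/d}$ if $d\ge3$, by Dudley \cite{Dudley}. The existence of the constant for $d\ge3$ is treated in \cite{DY,BB}.

Much less is known about the fluctuations. On a bounded domain, the bounded differences inequality gives a variance $O(1/n)$. Del Barrio and Loubes \cite{BL} and del Barrio, Gonz\'alez-Sanz and Loubes \cite{BGL} prove central limit theorems at the scale $n^{-1/2}$ for strictly convex costs, but their limit is zero when the sample is drawn from the reference measure. Nondegenerate limits under this null hypothesis are available on finite spaces \cite{SM} and under restrictions on the complexity of the dual problem \cite{HKMS}. For the quadratic cost one can linearize the Monge--Amp\`ere equation \cite{AST,GHO}, a device which is specific to that cost. Recent work on related optimization problems includes the concentration bounds of D'Achille, Mattesini and Trevisan \cite{DMT} and the study of Gaussian fluctuations in the plane by Su \cite{Su}.

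Finding an analogue of \eqref{E:Line} for absolutely continuous laws on $\R^d$ is a long-standing problem of statistical optimal transport; see the surveys \cite{PZ,Survey}. To our knowledge, neither a nondegenerate limit law nor the order of the variance of $W(P_n,P)$ was known for such a law in any dimension $d\ge3$.

In this paper we solve the problem for $d\ge5$. If $P$ has a density bounded away from $0$ and $\infty$ on a convex body or a torus, then the standardized distance is asymptotically normal, with a polynomial rate. For the uniform law on the torus we obtain
\begin{equation}\label{E:Intro}
 n^{1/2+1/d}\big(W(P_n,P)-\E[W(P_n,P)]\big)\Rightarrow\cN(0,\sigma_d^2),\qquad 0<\sigma_d<\infty .
\end{equation}

Our approach is related to the work of Krebs \cite{Krebs} on the Bahadur representation \cite{Bahadur} for stabilizing scores. Two mechanisms operate there. First, a monotone distribution function with a density bounded below can be inverted, so a small change of mass moves a quantile only slightly. Second, stabilizing scores can be replaced by versions truncated to a ball, and limit theorems then follow from the martingale differences created by resampling, in the tradition of \cite{KL,PY}.

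In \cite{Krebs} stabilization is a hypothesis, and for optimal transport it is the main difficulty. We use the second mechanism, and prove stabilization by an argument that resembles the first. The Kantorovich potential is a multivariate quantile (compare \cite{CGHH}): its values at the sample points are determined by the requirement that each point receives the same mass. We invert this requirement level by level, with the isoperimetric inequality in the role of the lower bound on the density. This gives a deterministic bound on the response of the potential to one new observation. The bound is square integrable precisely when $d\ge5$.

Several other ideas are borrowed. The iteration over level sets is Stampacchia's \cite{Stampacchia}, and the weight in our energy estimate is a lower bound for the transport density of Evans and Gangbo \cite{EG}. Combining Green function bounds with a variance inequality is familiar from stochastic homogenization \cite{GO,BSW}, and the critical dimension four also appears for random-field surfaces \cite{DHP}. Stabilization in mean is used for normal approximation in \cite{LPY}, and uniqueness of stationary optimizers in transport goes back to \cite{HS}.

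We conclude this section with the notation. We write $|A|$ for Lebesgue measure, $\#A$ for cardinality and $\mu(f)$ for $\int f\diff\mu$. The class of $1$-Lipschitz functions is $\Lip$; it is closed under maxima and minima. The standard normal distribution function is $\Phi$. The positive constants $c,C,\alpha$ may change from line to line. They depend only on the domain $S$, the density bound $\kappa$ introduced below, and fixed exponents.

The paper is organized as follows. Section~\ref{S:Model} introduces the setting and the response estimate. Section~\ref{S:Main} contains the main results and Section~\ref{S:Appl} their applications. The proofs are in Sections~\ref{S:ProofsModel} and \ref{S:ProofsMain}, and Section~\ref{S:Tools} collects standard tools.

\section{Potentials and add-one costs}\label{S:Model}
Let $d\ge3$, and let $S$ be either a convex body of volume one in $\R^d$ or the torus $\R^d/\Z^d$. Let $P$ and $Q$ be probability measures on $S$ whose densities take values in $[\kappa^{-1},\kappa]$. From now on the sample is drawn from $Q$, its empirical measure is $Q_n$, and
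\[
 W_n=W(Q_n,P).
\]
The null hypothesis is $Q=P$. Allowing $Q\ne P$ costs nothing in the proofs.

We work on the dilated domain $S_n=n^{1/d}S$, for $n\ge4$, and keep the symbols $P,Q,X_i$ for the dilated objects. Thus both densities lie between $(\kappa n)^{-1}$ and $\kappa/n$. We write $|x-y|$ for the geodesic distance and $B(x,s)$ for the open ball in $S_n$. Note that $cs^d\le|B(x,s)|\le Cs^d$ for $s\le\diam S_n$, and that $\diam S_n\le Cn^{1/d}$.

For a finite set $\cY\subseteq S_n$ put
\[
 \mu_\cY=\sum_{y\in\cY}(\delta_y-P),\qquad H(\cY)=\max_{f\in\Lip}\mu_\cY(f).
\]
Then $H(\cX_n)=n^{1+1/d}W_n$ almost surely, where $\cX_n=\{X_1,\ldots,X_n\}$.

Let $\cY\ne\emptyset$, and fix an optimal transport plan from $\#\cY\cdot P$ to $\sum_{y\in\cY}\delta_y$. By Kantorovich--Rubinstein duality \cite{Villani}, for every maximizer $f$ the plan is concentrated on pairs $(z,y)$ with $z$ in the \emph{cell}
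\[
 \cC_y=\{z\in S_n: f(z)=f(y)-|z-y|\}.
\]
Each cell is closed and star-shaped about $y$. Distinct cells overlap in null sets, because the level sets of $z\mapsto|z-y|-|z-y'|$ are null. Hence the cells cover $S_n$, and
\begin{equation}\label{E:Mass}
 P(\cC_y)=1/\#\cY\qquad(y\in\cY).
\end{equation}
On the torus we identify $\cC_y$, up to a null set, with its star-shaped lift to $\R^d$.

At almost every $z$, the gradient $\nabla f(z)$ is the unit vector pointing to the point to which the plan sends $z$. So the maximizer is unique up to a constant. The \emph{potential} $f_\cY$ is the maximizer with $P(f_\cY)=0$. By uniqueness and compactness it depends continuously on the points of $\cY$.

The functional $H(\cY)$ is the sum of the scores $\#\cY\int_{\cC_y}|z-y|\,P(\mathrm dz)$. Through \eqref{E:Mass}, each score depends on the entire sample. The next result measures this dependence, for arbitrary configurations.

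\begin{theorem}[Response of the potential]\label{T:Response}
Let $d\ge3$ and $q>d/(d-2)$. There are $C,\alpha>0$ such that, whenever $n/2\le\#\cY\le n$ and $x\in S_n\setminus\cY$, the function $u=f_{\cY\cup\{x\}}-f_\cY$ satisfies
\begin{equation}\label{E:Response}
 \int_{S_n}|u(z)|^q\diff z\le C\qquad\text{and}\qquad|u(z)|\le C(1+|z-x|)^{-\alpha}\quad(z\in S_n).
\end{equation}
\end{theorem}

The exponent $d/(d-2)$ is that of the Green function of the Laplacian. For $d\ge5$ we fix $q\in(d/(d-2),2)$ once and for all. Then \eqref{E:Response} gives
\begin{equation}\label{E:Tail}
 \int_{S_n}u^2\diff z\le C,\qquad\int_{S_n\setminus B(x,R)}u^2\diff z\le CR^{-\alpha}.
\end{equation}

Finally, define the \emph{add-one cost} and its \emph{correction term} by
\[
 D(x,\cY)=H(\cY\cup\{x\})-H(\cY),\qquad r(x,\cY)=D(x,\cY)-f_\cY(x).
\]
Testing each of the two maximization problems with the potential of the other gives $f_\cY(x)\le D(x,\cY)\le f_{\cY\cup\{x\}}(x)$. In particular $|D(x,\cY)|\le\diam S_n$ for every $\cY$. In the setting of Theorem~\ref{T:Response} there is a constant $C_0$ with
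\begin{equation}\label{E:Sandwich}
 0\le r(x,\cY)\le u(x)\le C_0 .
\end{equation}

\section{Main results}\label{S:Main}
The first result takes the place of a radius of stabilization. In mean square, the add-one cost is determined by the nearby observations.

\begin{theorem}[Stabilization]\label{T:Stab}
Let $d\ge5$ and $\cY=\{X_1,\ldots,X_{n-1}\}$. Then, for $1\le R\le n^{1/d}$,
\begin{align}
 \int\V\big(D(x,\cY)\big)\,Q(\mathrm dx)&\le C,\label{E:Stab1}\\
 \int\E\big[\V\big(D(x,\cY)\,\big|\,\cY\cap B(x,R)\big)\big]\,Q(\mathrm dx)&\le CR^{-\alpha}.\label{E:Stab2}
\end{align}
\end{theorem}

\begin{theorem}[Central limit theorem]\label{T:CLT}
Let $d\ge5$. There are $c,C,\alpha,n_0>0$, depending only on $S$ and $\kappa$, such that for $n\ge n_0$ we have $\V(W_n)\ge c\,n^{-1-2/d}$ and
\[
 \sup_{t\in\R}\Big|\p\Big(\frac{W_n-\E[W_n]}{\sqrt{\V(W_n)}}\le t\Big)-\Phi(t)\Big|\le Cn^{-\alpha}.
\]
\end{theorem}

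The bound is uniform in $P$ and $Q$. It therefore covers the null hypothesis, fixed alternatives, and alternatives which approach $P$ at any speed.

\begin{theorem}[Variance asymptotics]\label{T:Var}
Let $S$ be the torus and let $P=Q$ be uniform.
\begin{itemize}
\item[(i)] If $d\ge5$, then $n^{1+2/d}\V(W_n)\to\sigma_d^2\in(0,\infty)$. Consequently, \eqref{E:Intro} holds.
\item[(ii)] If $d\in\{3,4\}$, then $\V(W_n)=O(n^{-2+2/d+\varepsilon})$ for every $\varepsilon>0$.
\end{itemize}
\end{theorem}

A formula for $\sigma_d^2$ in terms of a Poisson process is given in \eqref{E:Sigma}.

We comment on the scope of these results. We prove no limit law for $d\le4$. There the Green function is not square integrable at infinity, and we expect long-range density fluctuations to change the normalization in \eqref{E:Intro}. Outside the setting of Theorem~\ref{T:Var} we do not determine the exact order of the variance. The proof of Theorem~\ref{T:Response} uses that the reference measure has a density, so it does not apply to the distance between two empirical measures.

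\section{Applications}\label{S:Appl}
The Wasserstein goodness-of-fit test rejects the hypothesis $Q=P$ for large values of $W_n$. Let $\psi_{p,n}$ be the $p$-quantile of the law of $W_n$ under this hypothesis.

\begin{cor}[Critical values]
Let $d\ge5$ and $0<p_0\le p_1<1$. Uniformly in $p\in[p_0,p_1]$,
\[
 \psi_{p,n}=\E[W_n]+\sqrt{\V(W_n)}\,\big(\Phi^{-1}(p)+O(n^{-\alpha})\big).
\]
For the uniform law on the torus, $\psi_{p,n}=\E[W_n]+n^{-1/2-1/d}(\sigma_d\Phi^{-1}(p)+o(1))$.
\end{cor}
\begin{proof}
By Theorem~\ref{T:CLT}, the standardized quantile lies between $\Phi^{-1}(p-Cn^{-\alpha})$ and $\Phi^{-1}(p+Cn^{-\alpha})$. The function $\Phi^{-1}$ is Lipschitz on compact subsets of $(0,1)$. The last statement follows from Theorem~\ref{T:Var}.
\end{proof}

The proofs also identify the size of the optimal test function. On the original scale, let $\varphi_n$ be the $1$-Lipschitz function with $P(\varphi_n)=0$ which attains the supremum defining $W_n$.

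\begin{cor}[Empirical potentials]
In the setting of Theorem~\ref{T:Var}\,(i), for every $z\in S$ the variable $n^{1/d}\varphi_n(z)$ converges in distribution, together with its second moment, to a nondegenerate centered limit.
\end{cor}
\begin{proof}
By translation invariance we may take $z=0$. Convergence to $f_\infty(0)$ is contained in Proposition~\ref{P:Limit}. If $f_\infty(0)$ were almost surely constant, stationarity and continuity would make $f_\infty$ a constant function. This contradicts $|\nabla f_\infty|=1$ a.e.
\end{proof}

\section{Proof of the result in Section~\ref{S:Model}}\label{S:ProofsModel}
Let $\cY_0,\cY_1$ be the sets $\cY$ and $\cY\cup\{x\}$, \emph{in either order}. Write $f_i$, $\mu_i$ and $\cC^i_y$ for the corresponding potentials, signed measures and cells. Let
\[
 g=f_1-f_0-m,
\]
where $m$ is a median of $f_1-f_0$ under Lebesgue measure. We choose the medians so that reversing the order replaces $g$ by $-g$. The function $g$ is $2$-Lipschitz. For $t>0$ put
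\[
 \omega(t)=|\{g>t\}|\le n/2,\qquad\chi(t)=(\mu_1-\mu_0)^+(\{g>t\})\le1 .
\]
The following lemma is the inversion step. It bounds the size of a level set in terms of the mass $\chi(t)$ that has been added to it.

\begin{lemma}\label{L:Level}
For each $\theta\in(0,1)$ there is a $C$ such that for all $t>0$
\begin{equation}\label{E:Level}
 \omega(2t)^{1-1/d}\le C\,\chi(t)^{\theta/2}\Big(\frac{1+\omega(t)}{t}\Big)^{1-\theta/2}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: monotonicity.} The definition of the cells and the Lipschitz property give
\begin{equation}\label{E:Mono}
 g(z)\le g(y)\quad\text{for }z\in\cC^1_y,\qquad g(z)\ge g(y)\quad\text{for }z\in\cC^0_y .
\end{equation}
Let $U=\{g>t\}$. By the second inequality, $U$ contains $\cC^0_y$ for every $y\in\cY_0\cap U$. So \eqref{E:Mass} yields $\#(\cY_0\cap U)\le C\omega(t)$, and hence $\#(\cY_1\cap U)\le1+C\omega(t)$. By the first inequality, $U$ is covered by the cells $\cC^1_y$ with $y\in\cY_1\cap U$.

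In polar coordinates about $y$, write $\cC^1_y=\{y+se:|e|=1,\ 0\le s\le\rho(e)\}$. Define $\ell(y+se)=\rho(e)-s$, the distance to the end of the ray. This defines $\ell$ almost everywhere on $S_n$. For $\gamma\in(0,1)$,
\[
 \int_{\cC^1_y}\ell^{-\gamma}\le C\int\rho(e)^{d-\gamma}\diff e\le C(1+|\cC^1_y|)\le C .
\]
Summing over $y\in\cY_1\cap U$, we obtain
\begin{equation}\label{E:Weight}
 \int_U\ell^{-\gamma}\le C(1+\omega(t)).
\end{equation}

\emph{Step 2: an energy bound.} Put $h=\min\{(g-t)^+,t\}$. Then
\[
 f_0+h=\min\big\{\max\{f_0,f_1-m-t\},\,f_0+t\big\}\in\Lip .
\]
Since $f_0$ is optimal, $\mu_0(h)\le0$. Therefore
\begin{equation}\label{E:Flux}
 \mu_1(h)\le(\mu_1-\mu_0)(h)\le t\chi(t).
\end{equation}
On the other hand, \eqref{E:Mass} gives
\[
 \mu_1(h)=\#\cY_1\sum_{y\in\cY_1}\int_{\cC^1_y}\big(h(y)-h(z)\big)\,P(\mathrm dz),
\]
and the integrands are nonnegative by \eqref{E:Mono}.

At almost every $z=y+se\in\cC^1_y$ we have $\nabla f_1=-e$ and $|\nabla f_0|=1$. Thus
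\[
 e\cdot\nabla g=-1-e\cdot\nabla f_0=-\tfrac12|\nabla g|^2 .
\]
Almost everywhere, $\nabla h$ equals $\nabla g$ on $\{t<g<2t\}$ and vanishes elsewhere. So $e\cdot\nabla h=-\frac12|\nabla h|^2$ as well. Integrating along rays and using Fubini's theorem,
\[
 \int_{\cC^1_y}\big(h(y)-h(z)\big)\diff z
 =\frac12\int\!\!\int_0^{\rho(e)}|\nabla h(y+se)|^2\int_s^{\rho(e)}\tau^{d-1}\diff\tau\diff s\diff e
 \ge\frac12\int_{\cC^1_y}\ell\,|\nabla h|^2 .
\]
The density of $\#\cY_1\cdot P$ is at least $1/(2\kappa)$. Together with \eqref{E:Flux}, this shows
\begin{equation}\label{E:Energy}
 \int_{S_n}\ell\,|\nabla h|^2\le Ct\chi(t).
\end{equation}

\emph{Step 3: isoperimetry.} The function $h$ vanishes on at least half of $S_n$ and equals $t$ on $\{g>2t\}$. Moreover $|\nabla h|\le2$, and $\nabla h=0$ a.e.\ outside $U$. By Lemma~\ref{L:Sobolev} and H\"older's inequality,
\[
 t\,\omega(2t)^{1-1/d}\le C\int|\nabla h|\le C\int_U|\nabla h|^\theta
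 \le C\Big(\int\ell\,|\nabla h|^2\Big)^{\theta/2}\Big(\int_U\ell^{-\theta/(2-\theta)}\Big)^{1-\theta/2}.
\]
Since $\theta/(2-\theta)<1$, the claim follows from \eqref{E:Weight} and \eqref{E:Energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Response}]
\emph{Step 1: integrability.} Put $\beta=(1-\theta/2)d/(d-1)$. As $\theta\uparrow1$, we have $\beta\downarrow d/(2d-2)<1$ and $q_0:=\beta/(1-\beta)\downarrow d/(d-2)$. Fix $\theta$ such that $\beta<1$ and $q_0<q$.

Let $M=\sup_{0<t\le2}t^{q_0}(1+\omega(t))$, which is finite. Since $\chi\le1$ and $\beta(q_0+1)=q_0$, Lemma~\ref{L:Level} gives $\omega(2t)\le CM^\beta t^{-q_0}$ for $t\le1$. Hence $M\le C+CM^\beta$, and so $M\le C$. That is,
\begin{equation}\label{E:Weak}
 1+\omega(t)\le Ct^{-q_0}\qquad(0<t\le2).
\end{equation}
If $g(z)=1+2s$ with $s>0$, then $g>1$ on $B(z,s)$, so $cs^d\le\omega(1)\le C$. Thus $g\le C$. These bounds hold for both orders of $\cY_0$ and $\cY_1$. Consequently,
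\begin{equation}\label{E:gq}
 \sup|g|\le C,\qquad\int_{S_n}|g|^q\le C .
\end{equation}

\emph{Step 2: the positive part.} Take $\cY_1=\cY\cup\{x\}$, so that $\mu_1-\mu_0=\delta_x-P$. We claim that every component $U'$ of $\{g>t\}$ contains $x$. Put $h=(g-t)\mathbf 1_{U'}$. Both $f_0+h$ and $f_1-h$ belong to $\Lip$ by Lemma~\ref{L:Glue}. Optimality gives $\mu_0(h)\le0\le\mu_1(h)$, so $h(x)\ge P(h)>0$. This proves the claim.

Suppose now that $g(z)>2t$ with $t\le1$. Then $x$ and $z$ are joined by a path in $\{g>2t\}$. Along this path we find at least $|z-x|/(2t)$ disjoint balls of radius $t/2$, and they all lie in $\{g>t\}$. By \eqref{E:Weak}, $|z-x|\,t^{d-1}\le Ct^{-q_0}$. Together with \eqref{E:gq}, this yields
\[
 g(z)\le C(1+|z-x|)^{-1/(q_0+d-1)} .
\]

\emph{Step 3: the negative part.} Take the reverse order, so that $\mu_1-\mu_0=P-\delta_x$. Then $\chi(t)\le C\omega(t)/n$. Suppose that $\max g>0$, and let $t=\min\{1,\frac14\max g\}$. The set $\{g>2t\}$ contains a ball of radius $t$. So \eqref{E:Level} and \eqref{E:Weak} give
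\[
 t^{d-1}\le C\big(t^{-q_0}/n\big)^{\theta/2}\,t^{-(q_0+1)(1-\theta/2)} .
\]
Hence $t\le Cn^{-\alpha}$, and by \eqref{E:gq} also $\max g\le Cn^{-\alpha}$.

\emph{Step 4: conclusion.} In the order of Step 2 we have $u=g-P(g)$, and $|P(g)|\le Cn^{-1/q}$ by \eqref{E:gq}. This gives the first bound in \eqref{E:Response}. The second follows from Steps 2 and 3, because $|z-x|\le Cn^{1/d}$.
\end{proof}

\section{Proofs of the results in Section~\ref{S:Main}}\label{S:ProofsMain}
Throughout this section $d\ge5$, except in the proof of Theorem~\ref{T:Var}\,(ii).

\subsection{Stabilization}
We first truncate the correction term. For $f\in\Lip$, let $\cV_s(x,f)$ be the set of functions $v\ge0$ which vanish outside $B(x,s)$ and satisfy $f+v\in\Lip$. Define
\[
 r_s(x,\cY,f)=\sup\big\{\mu_{\cY\cup\{x\}}(v):v\in\cV_s(x,f)\big\}.
\]
This quantity depends on $\cY$ only through $\#\cY$ and $\cY\cap B(x,s)$.

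\begin{lemma}\label{L:Trunc}
Let $n/2\le\#\cY\le n$, $x\notin\cY$ and $1\le s\le n^{1/d}$.
\begin{itemize}
\item[(i)] We have $0\le r(x,\cY)-r_s(x,\cY,f_\cY)\le Cs^{-\alpha}$.
\item[(ii)] For $f,f'\in\Lip$,
\[
 |r_s(x,\cY,f)-r_s(x,\cY,f')|\le C\big(s^d+\#(\cY\cap B(x,s))\big)\sup_{B(x,s)}|f-f'| .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Write $\mu^*=\mu_{\cY\cup\{x\}}$.

(i) Let $f=f_\cY$ and $u=f_{\cY\cup\{x\}}-f$. Since $\mu^*(f)=H(\cY)+f(x)$,
\[
 r(x,\cY)=\mu^*(u)=\max\{\mu^*(v):f+v\in\Lip\}.
\]
This gives the lower bound. By \eqref{E:Response} there is a $\tau=Cs^{-\alpha}$ such that $u\le\tau$ outside $B(x,s)$. Then $(u-\tau)^+\in\cV_s(x,f)$. Also $f+\min\{u,\tau\}\in\Lip$, so $\mu_\cY(\min\{u,\tau\})\le0$. Therefore
\[
 r(x,\cY)-r_s(x,\cY,f)\le\mu^*(\min\{u,\tau\})\le\tau+P(|u|)\le\tau+Cn^{-1/q}\le Cs^{-\alpha}.
\]

(ii) Let $\varepsilon=\sup_{B(x,s)}|f-f'|$ and $v\in\cV_s(x,f)$. Put $v'=(f+v-f'-\varepsilon)^+$ on $B(x,s)$, and $v'=0$ elsewhere. The function $\max\{f',f+v-\varepsilon\}\in\Lip$ equals $f'$ on the boundary of the ball. So $v'\in\cV_s(x,f')$ by Lemma~\ref{L:Glue}. Moreover $|v-v'|\le2\varepsilon$, whence
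\[
 |\mu^*(v)-\mu^*(v')|\le2\varepsilon\,|\mu^*|(B(x,s)).
\]
Take the supremum over $v$, and then exchange $f$ and $f'$.
\end{proof}

For the rest of the section, $\cY=\{X_1,\ldots,X_{n-1}\}$. We put $u_i=f_\cY-f_{\cY\setminus\{X_i\}}$; Theorem~\ref{T:Response} applies to each $u_i$.

\begin{proof}[Proof of Theorem~\ref{T:Stab}]
By Lemma~\ref{L:ES} and \eqref{E:Tail},
\[
 \int_{S_n}\V(f_\cY(z))\diff z\le\sum_{i<n}\E\int u_i^2\le Cn .
\]
Together with \eqref{E:Sandwich}, this proves \eqref{E:Stab1}. It also proves \eqref{E:Stab2} for bounded $R$, so we may assume that $R$ is large.

\emph{Step 1: the potential.} Put $w(z)=\E[\V(f_\cY(z)\mid\cY\cap B(z,R/2))]$. Condition on the labels and positions of the observations in $B(z,R/2)$. By symmetry, the labels do not affect the conditional law of $\cY$. The remaining observations are conditionally iid, so Lemma~\ref{L:ES} gives
\[
 w(z)\le\sum_{i<n}\E\big[\mathbf 1\{X_i\notin B(z,R/2)\}\,u_i(z)^2\big].
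\]
Integrating over $z$ and using \eqref{E:Tail}, we get
\begin{equation}\label{E:w}
 \int_{S_n}w(z)\diff z\le CnR^{-\alpha}.
\end{equation}

Fix $x$, and let $\cY'$ be a conditionally independent copy of $\cY$ given $\cY\cap B(x,R)$. The integrand in \eqref{E:Stab2} equals $\frac12\E[(D(x,\cY)-D(x,\cY'))^2]$. If $|z-x|\le R/2$, then $B(z,R/2)\subseteq B(x,R)$, and therefore
\begin{equation}\label{E:Copy}
 \E\big[(f_\cY(z)-f_{\cY'}(z))^2\big]\le2w(z).
\end{equation}
Taking $z=x$ and using \eqref{E:w}, we see that the potential contributes at most $CR^{-\alpha}$ to \eqref{E:Stab2}.

\emph{Step 2: the correction term.} Let $1\le s\le R/2-1$, and put
\[
 \varepsilon_x=\min\Big\{1,\ \sup_{B(x,s)}|f_\cY-f_{\cY'}|\Big\}.
\]
As $f_\cY-f_{\cY'}$ is $2$-Lipschitz, we have $\varepsilon_x^{d+2}\le C\int_{B(x,s+1)}(f_\cY-f_{\cY'})^2$. By \eqref{E:w} and \eqref{E:Copy},
\[
 \int\E[\varepsilon_x^{d+2}]\,Q(\mathrm dx)\le Cs^dR^{-\alpha}.
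\]
The sets $\cY$ and $\cY'$ have the same cardinality and agree in $B(x,s)$. So Lemma~\ref{L:Trunc} and \eqref{E:Sandwich} imply
\[
 (r(x,\cY)-r(x,\cY'))^2\le Cs^{-\alpha}+C\varepsilon_x\big(s^d+\#(\cY\cap B(x,s))\big).
\]
The number of points in the ball has $L^2$-norm at most $Cs^d$. By H\"older's inequality,
\[
 \int\E\big[(r(x,\cY)-r(x,\cY'))^2\big]\,Q(\mathrm dx)\le Cs^{-\alpha}+Cs^d(s^dR^{-\alpha})^{1/(d+2)} .
\]
Choosing $s$ to be a sufficiently small power of $R$ completes the proof.
\end{proof}

\subsection{The asymptotic normality}
Let $\cF_j=\sigma(X_1,\ldots,X_j)$ and $s_n^2=\V(H(\cX_n))$. Then $H(\cX_n)-\E[H(\cX_n)]=\sum_{j=1}^nM_j$, where
\[
 M_j=\E[H(\cX_n)\mid\cF_j]-\E[H(\cX_n)\mid\cF_{j-1}].
\]
Write $H(\cX_n)=H(\cX_n\setminus\{X_j\})+D(X_j,\cX_n\setminus\{X_j\})$. The set $\cX_n\setminus\{X_j\}$ is independent of $X_j$, and given $\cF_{j-1}$ it has the same law as $\cY$. Hence
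\[
 M_j=A_j(X_j)-Q(A_j),\qquad\text{where }A_j(x)=\E[D(x,\cY)\mid\cF_{j-1}].
\]
In particular $|M_j|\le Cn^{1/d}$. With $\|\cdot\|_Q$ the norm of $L^2(Q)$, the conditional variances are
\[
 V_j:=\E[M_j^2\mid\cF_{j-1}]=\inf_{b\in\R}\|A_j-b\|_Q^2,\qquad\text{and}\qquad s_n^2=\sum_{j=1}^n\E[V_j].
\]

\begin{proposition}\label{P:Lower}
We have $s_n^2\ge cn$ for all sufficiently large $n$.
\end{proposition}
\begin{proof}
For a function $f$ put $J(f)=\inf_{b\in\R}\|(|f-b|-C_0)^+\|_Q$. Then $|J(f)-J(f')|\le\|f-f'\|_Q$.

Let $K=2C_0+4$, and suppose that $B(z,K)$ contains no point of $\cY$. Move from $z$ towards the sample point whose cell contains $z$. At distance $K$ we reach a point $z'$ with $f_\cY(z')=f_\cY(z)+K$. For any $b$, one of $z,z'$ satisfies $|f_\cY-b|\ge C_0+2$. Then $(|f_\cY-b|-C_0)^+\ge1$ on the unit ball about that point. So $B(z,K+1)$ contributes at least $c/n$ to $\|(|f_\cY-b|-C_0)^+\|_Q^2$, whatever the value of $b$.

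For large $n$ there are at least $cn$ disjoint balls $B(z,K+1)$, and each $B(z,K)$ is empty with probability at least $c$. Hence $\E[J(f_\cY)^2]\ge c_1$ for some $c_1>0$.

Let $\bar f_j=\E[f_\cY\mid\cF_{j-1}]$. By \eqref{E:Sandwich} we have $|A_j-\bar f_j|\le C_0$, so that
\[
 \sqrt{V_j}\ge J(\bar f_j)\ge J(f_\cY)-\|f_\cY-\bar f_j\|_Q .
\]
Lemma~\ref{L:ES}, applied to $X_j,\ldots,X_{n-1}$, and \eqref{E:Tail} give $\E\|f_\cY-\bar f_j\|_Q^2\le C(n-j)/n$. By Minkowski's inequality, $\E[V_j]\ge c_1/4$ whenever $n-j\le c_2n$, for a suitable $c_2>0$. Summing over these $j$ proves the claim.
\end{proof}

\begin{proposition}\label{P:Conc}
Uniformly in $1\le j\le n$,
\[
 \E\big|V_j-\E[V_j]\big|\le Cn^{-\alpha}(1+\E[V_j])\qquad\text{and}\qquad\V(Q(A_j))\le Cn^{-\alpha}.
\]
\end{proposition}
\begin{proof}
Let $R=n^{(d-4)/(4d^2)}$. Define the truncated quantities
\[
 D^R(x)=\E[D(x,\cY)\mid\cY\cap B(x,R)],\qquad A_j^R(x)=\E[D^R(x)\mid\cF_{j-1}],\qquad V_j^R=\inf_b\|A_j^R-b\|_Q^2 .
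\]
By Jensen's inequality and Theorem~\ref{T:Stab}, $\Delta=\|A_j-A_j^R\|_Q$ satisfies $\E[\Delta^2]\le CR^{-\alpha}$. Moreover,
\[
 |V_j-V_j^R|\le\Delta\big(2\sqrt{V_j}+\Delta\big),\qquad|Q(A_j)-Q(A_j^R)|\le\Delta .
\]
In particular, $\E|V_j-V_j^R|\le CR^{-\alpha/2}(1+\E[V_j])$.

The value $A_j^R(x)$ depends only on those of $X_1,\ldots,X_{j-1}$ which lie in $B(x,R)$. Replacing one observation thus changes $A_j^R$ only on two balls of radius $R$, whose $Q$-measure is at most $CR^d/n$. Since $|A_j^R|\le Cn^{1/d}$, both $V_j^R$ and $Q(A_j^R)$ change by at most $Cn^{2/d-1}R^d$. By Lemma~\ref{L:ES}, their variances are at most
\[
 Cn^{4/d-1}R^{2d}=Cn^{-(d-4)/(2d)} .
\]
Combining these estimates gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:CLT}]
The variance bound is Proposition~\ref{P:Lower}, since $H(\cX_n)=n^{1+1/d}W_n$. Put $V=s_n^{-2}\sum_jV_j$. Propositions~\ref{P:Lower} and \ref{P:Conc} give
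\[
 \E|V-1|\le Cn^{-\alpha}\,\frac{n+s_n^2}{s_n^2}\le Cn^{-\alpha},\qquad 0\le V\le Cn^{2/d}.
\]
So, for a sufficiently small fixed $\delta>0$, we have $\E|V-1|^{1+\delta}\le Cn^{2\delta/d-\alpha}\le Cn^{-\alpha/2}$. Furthermore,
\[
 \sum_{j=1}^n\E|M_j/s_n|^{2+2\delta}\le(Cn^{1/d}/s_n)^{2\delta}\le Cn^{-\delta(1-2/d)} .
\]
Lemma~\ref{L:Haeusler} completes the proof.
\end{proof}

\subsection{The limit of the variance}
In this subsection $S$ is the torus and $P=Q$ is uniform. Let $\eta_n$ and $f_n$ be the periodic extensions of $\cY$ and $f_\cY$ to $\R^d$. The pair $(\eta_n,f_n)$ is stationary, and $\E[f_n(0)]=0$. We use the vague topology for configurations and locally uniform convergence for functions. Then $\eta_n$ converges in distribution to a Poisson process $\eta$ of unit intensity.

\begin{proposition}\label{P:Limit}
There are measurable functions $f_\infty$ and $D_\infty$ of $\eta$ such that
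\[
 \big(\eta_n,f_n,D(0,\cY)\big)\Rightarrow\big(\eta,f_\infty,D_\infty(\eta)\big).
\]
The field $f_\infty$ is stationary, with $|\nabla f_\infty|=1$ a.e. The sequences $f_n(0)^2$ and $D(0,\cY)^2$ are uniformly integrable.
\end{proposition}
\begin{proof}
\emph{Step 1: spatial averages.} For $1\le K\le n^{1/d}$, write $\langle f\rangle_K$ for the average of $f$ over $[0,K]^d$. By \eqref{E:Response}, $\langle|u_1|^q\rangle_K\le CK^{-d}$. By stationarity,
\[
 \E\langle|u_1|^q\rangle_K=n^{-1}\,\E\int_{S_n}|u_1|^q\le C/n .
\]
Since $q<2$, Lemma~\ref{L:ES} and Jensen's inequality yield
\begin{equation}\label{E:Avg}
 \E\big[\langle f_n\rangle_K^2\big]\le n\,\E\big[\langle|u_1|^q\rangle_K^{2/q}\big]\le CK^{-d(2/q-1)} .
\end{equation}
Also $|f_n(0)-\langle f_n\rangle_K|\le K\sqrt d$. Hence $f_n(0)^2$ is uniformly integrable, and by \eqref{E:Sandwich} so is $D(0,\cY)^2$. The sequence $(\eta_n,f_n)$ is therefore tight. Every subsequential limit $(\eta,f)$ satisfies \eqref{E:Avg} for all $K\ge1$, by Fatou's lemma.

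\emph{Step 2: a variational problem.} Call a random $f\in\Lip$ \emph{admissible} if $(\eta,f)$ is stationary and $\E[f(0)^2]<\infty$. Its value is
\[
 \val(f)=\E\Big[\sum_{y\in\eta\cap[0,1)^d}f(y)\Big]-\E[f(0)].
\]
The same expression for $(\eta_n,f_n)$ equals $\E[H(\cY)]/n$. The sums involved are bounded in $L^{3/2}$, by H\"older's inequality. So a limit along a subsequence is admissible, and its value is the limit of $\E[H(\cY)]/n$ along that subsequence.

Conversely, let $f$ be admissible. Put $\Lambda=[0,n^{1/d}]^d$ and $\vartheta(z)=\dist(z,\partial\Lambda)$, and define $h=\max\{-\vartheta,\min\{f,\vartheta\}\}$ on $\Lambda$. This function vanishes on $\partial\Lambda$, so it is $1$-Lipschitz on the torus $S_n$. With $N=\#(\eta\cap\Lambda)$,
\[
 \sum_{y\in\eta\cap\Lambda}h(y)-\int_\Lambda h\le H(\eta\cap\Lambda)+n^{1/d}|N-n| .
\]
We have $|h-f|\le|f|$ on $\Lambda$, and $|h-f|\le(|f|-K)^+$ where $\vartheta\ge K$. Letting $n\to\infty$ and then $K\to\infty$, we see that the left-hand side has expectation $n\val(f)+o(n)$.

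Adding or deleting a point changes $H$ by at most $Cn^{1/d}$. So the right-hand side has expectation at most $\E[H(\cY)]+Cn^{1/d+1/2}$. Consequently, $\val(f)\le\liminf_n\E[H(\cY)]/n$. We conclude that every subsequential limit maximizes $\val$ among admissible fields.

\emph{Step 3: uniqueness.} Take two subsequential limits, possibly with the same law. Realize them as $(\eta,f)$ and $(\eta,f')$, with $f$ and $f'$ conditionally independent given $\eta$. The triple is stationary, so $k=(f+f')/2$ is also a maximizer. Define
\[
 \tilde k(z)=\sup_{y\in\eta}\big(k(y)-|z-y|\big).
\]
Then $\tilde k\in\Lip$, $\tilde k=k$ on $\eta$, and $k(z)-2\dist(z,\eta)\le\tilde k(z)\le k(z)$. Thus $\tilde k$ is admissible, with
\[
 \val(\tilde k)=\val(k)+\E[k(0)-\tilde k(0)].
\]
Maximality, stationarity and continuity force $\tilde k=k$ almost surely.

Let $z\notin\eta$. Choose $y_i\in\eta$ approaching the supremum in $\tilde k(z)$, such that the directions from $z$ to $y_i$ converge to a unit vector $e$. Then $k(z+te)=k(z)+t$ for $0\le t\le\dist(z,\eta)$. Since $f$ and $f'$ are $1$-Lipschitz, each of them satisfies the same identity. Therefore $\nabla f=\nabla f'$ a.e., and both gradients have length one.

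It follows that $f-f'$ is constant in space. By \eqref{E:Avg} this constant is zero. For two copies of the same limit, this shows that the limit is a measurable function of $\eta$. For different limits, it shows that the functions coincide. Hence $(\eta_n,f_n)\Rightarrow(\eta,f_\infty)$.

\emph{Step 4: the add-one cost.} For a configuration $\zeta$ and $f\in\Lip$ on $\R^d$, let
\[
 \varrho_s(\zeta,f)=\sup\Big\{v(0)+\sum_{y\in\zeta}v(y)-\int v:\ v\in\cV_s(0,f)\Big\}.
\]
Since $\#\cY+1=n$, we have $r_s(0,\cY,f_\cY)=\varrho_s(\eta_n,f_n)$ for $s<n^{1/d}/2$.

The map $\varrho_s$ is jointly continuous. Indeed, it is locally Lipschitz in $f$ by the proof of Lemma~\ref{L:Trunc}\,(ii). It is continuous in $\zeta$, uniformly in $f$, because all competitors $v$ are $2$-Lipschitz and vanish outside a fixed ball.

It follows that $\varrho_s(\eta,f_\infty)\le C_0$, and this quantity increases with $s$. Define
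\[
 D_\infty(\eta)=f_\infty(0)+\lim_{s\to\infty}\varrho_s(\eta,f_\infty).
\]
The joint convergence now follows from the continuous mapping theorem and the uniform bound in Lemma~\ref{L:Trunc}\,(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Var}]
(i) Let $\cY^{(j)}$ be obtained from $\cY$ by resampling $X_j,\ldots,X_{n-1}$. By translation invariance,
\[
 \E[V_j]=\V(A_j(0))-\V(Q(A_j))=\Cov\big(D(0,\cY),D(0,\cY^{(j)})\big)-\V(Q(A_j)).
\]
The last term tends to zero by Proposition~\ref{P:Conc}.

Let $j/n\to t\in(0,1)$. The periodic extensions of $\cY$ and $\cY^{(j)}$ converge jointly to $(\eta,\eta^t)$. Here $\eta^t$ is obtained by keeping each point of $\eta$ independently with probability $t$ and adding an independent Poisson process of intensity $1-t$.

Consider any subsequential limit of the two configurations together with their add-one costs. By Proposition~\ref{P:Limit}, each limiting cost is the function $D_\infty$ of its own configuration. Uniform integrability then gives
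\[
 \E[V_j]\to\Cov\big(D_\infty(\eta),D_\infty(\eta^t)\big).
\]
By \eqref{E:Stab1} and translation invariance, $0\le\E[V_j]\le C$. Dominated convergence yields
\begin{equation}\label{E:Sigma}
 n^{1+2/d}\V(W_n)=\frac{s_n^2}{n}\longrightarrow\sigma_d^2:=\int_0^1\Cov\big(D_\infty(\eta),D_\infty(\eta^t)\big)\diff t .
\end{equation}
The limit is positive by Proposition~\ref{P:Lower}. Now \eqref{E:Intro} follows from Theorem~\ref{T:CLT}.

(ii) Let $q>d/(d-2)\ge2$. By \eqref{E:Response} and H\"older's inequality, $\int u_i^2\le Cn^{1-2/q}$. Lemma~\ref{L:ES} and translation invariance give $\V(f_\cY(0))\le Cn^{1-2/q}$. By \eqref{E:Sandwich}, the same bound holds for $\V(D(0,\cY))$.

The mean $b=\E[D(x,\cY)]$ does not depend on $x$. Applying Lemma~\ref{L:ES} with the functions $H(\cX_n\setminus\{X_j\})+b$, we find $s_n^2\le Cn^{2-2/q}$. As $q\downarrow d/(d-2)$, the exponent decreases to $4/d$. It remains to divide by $n^{2+2/d}$.
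\end{proof}

\section{Some useful results}\label{S:Tools}

\begin{lemma}[Gluing]\label{L:Glue}
Let $U\subseteq S_n$ be open, and let $f,f'\in\Lip$ agree on the boundary of $U$ relative to $S_n$. Then the function equal to $f'$ on $U$ and to $f$ elsewhere belongs to $\Lip$.
\end{lemma}
\begin{proof}
Only pairs $z\in U$, $z'\notin U$ need checking. A shortest path from $z$ to $z'$ meets the boundary of $U$. Split it there and add the two Lipschitz bounds.
\end{proof}

The next lemma is the classical Sobolev--Poincar\'e inequality on $S$. It is invariant under dilation, so its constant does not depend on $n$.

\begin{lemma}\label{L:Sobolev}
If $h$ is Lipschitz on $S_n$ and vanishes on a set of volume at least $n/2$, then $\|h\|_{L^{d/(d-1)}(S_n)}\le C\|\nabla h\|_{L^1(S_n)}$.
\end{lemma}

\begin{lemma}[Efron--Stein inequality, {\cite[Section 3.1]{BLM}}]\label{L:ES}
Let $G$ be a square integrable function of independent variables $Z_1,\ldots,Z_k$. For each $i$, let $G_i$ be a square integrable function of the variables other than $Z_i$. Then $\V(G)\le\sum_{i=1}^k\E[(G-G_i)^2]$.
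\end{lemma}

\begin{lemma}[Haeusler \cite{Haeusler}]\label{L:Haeusler}
For each $\delta>0$ there is a $C_\delta$ with the following property. If $N_1,\ldots,N_n$ are square integrable martingale differences for a filtration $(\cF_j)$, and $V=\sum_j\E[N_j^2\mid\cF_{j-1}]$, then
\[
 \sup_{t\in\R}\Big|\p\Big(\sum_{j=1}^nN_j\le t\Big)-\Phi(t)\Big|
 \le C_\delta\Big(\sum_{j=1}^n\E|N_j|^{2+2\delta}+\E|V-1|^{1+\delta}\Big)^{1/(3+2\delta)} .
\]
\end{lemma}

\end{document}
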